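\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\pa}{\partial}
\newcommand{\dbar}{\bar\partial}
\newcommand{\abs}[1]{\left\lvert#1\right\rvert}
\newcommand{\bracket}[1]{\left(#1\right)}
\newcommand{\ip}[1]{\left\langle#1\right\rangle}
\DeclareMathOperator{\Sym}{Sym}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{dfn}{Definition}[section]
\newtheorem{eg}{Example}[section]

\begin{document}

\title{Feynman Graph Sums and the Divergence\\ of the Topological String}
\author{Claude}
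\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the genus expansion of the B-model topological string diverges for projective Calabi-Yau threefolds whose moduli space is not locally symmetric. Every solution $F_g$ of the holomorphic anomaly equation grows at least like $g!$, along a subsequence, on every open set of moduli. No boundary condition is used.
\end{abstract}

\section{Introduction}

String perturbation theory is expected to diverge. Gross and Periwal \cite{GP} argued that the bosonic amplitude of genus $g$ grows at least like $g!$, and Shenker \cite{Shenker} predicted the rate $(2g)!$. For the topological string on a Calabi-Yau threefold, the series in question is
\begin{align}\label{series}
 \sum_{g\geq 2}\lambda^{2g-2}F_g ,
\end{align}
where the $F_g$ solve the holomorphic anomaly equation of Bershadsky, Cecotti, Ooguri and Vafa \cite{BCOV}. The individual terms are now accessible to mathematics. On elliptic curves they are sums of graph integrals, which S.~Li \cite{Li} showed to be almost modular forms. On compact threefolds they have been defined by quantum field theory \cite{CL,WY,LW} and as categorical enumerative invariants \cite{Costello,CT}. Shen and Tu \cite{ST} proved the anomaly equation for the latter.

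Much less is known about the series. Its divergence is the starting point of the non-perturbative theory \cite{GKKM}, where it is read off from the predicted form of $F_g$ near a large complex structure limit or a conifold point. Such arguments need a boundary point of the right kind, and a knowledge of all the $F_g$ there. In general, the anomaly equation leaves a holomorphic section free at each genus, and these sections might cancel any growth. We show that they cannot.

In this paper, $Y$ is a projective threefold with trivial canonical bundle and $H^1(Y,\mathcal O)=0$, and $B$ is its Kuranishi space. We write $\LL=H^{3,0}$ for the Hodge line bundle, $G_{j\bar i}$ for the Weil-Petersson metric, $C_{ijk}$ for the Yukawa coupling and $D$ for the metric connections. By a ``solution'' on an open set of $B$ we mean smooth sections $F_g$ of $\LL^{2g-2}$ for $g\geq2$, a $\pa$-closed $(1,0)$-form written $D_jF_1\,dx^j$, and a constant $\kappa$, such that
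\begin{align}
 \pa_{\bar i}D_jF_1&=\frac12 C_{jkl}\bar C^{kl}_{\bar i}-\kappa\, G_{j\bar i},\label{hae1}\\
 \pa_{\bar i}F_g&=\frac12\bar C^{jk}_{\bar i}\Big(D_jD_kF_{g-1}+\sum_{r=1}^{g-1}D_jF_r\,D_kF_{g-r}\Big),\qquad g\geq 2.\label{haeg}
\end{align}
In \cite{BCOV}, $\kappa=\chi/24-1$. Other normalizations of $\bar C$ amount to replacing $F_g$ by $c^{g-1}F_g$, which does not affect our statements.

\begin{thm}\label{main}
Suppose that the Weil-Petersson metric is not locally symmetric. Then every solution on a non-empty open set $U\subset B$ satisfies
$$
 \limsup_{g\to\infty}\bracket{\frac{1}{g!}\,\sup_U\|F_g\|}^{1/g}>0 ,
$$
where $\|\cdot\|$ is the Hodge norm. The series \eqref{series} has radius of convergence zero on a dense $G_\delta$ subset of $U$.
\end{thm}

By \cite{ST}, the categorical enumerative invariants of a simply connected $Y$, taken with the complex conjugate splitting, form a solution. So the theorem applies to these B-model amplitudes with no further hypothesis.

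In mirror symmetry one passes to a holomorphic limit, where the conjugate Hodge filtration is replaced by a constant Lagrangian subspace of $H^3$. The large radius, conifold and orbifold frames are examples. For these we assume the polynomial structure of Yamaguchi and Yau \cite{YY}, in the form of Definition \ref{finite}.

\begin{thm}\label{limits}
Keep the hypothesis of Theorem \ref{main}, and consider a solution of polynomial type. Then its holomorphic limit at any Lagrangian subspace satisfies the same lower bound, on every open set where it is defined.
\end{thm}

We do not obtain the predicted rate $(2g)!$. For the class of all solutions the rate $g!$ is optimal (Example \ref{optimal}). The geometric hypothesis, which also excludes rigid threefolds, cannot be dropped: if $C=0$, as for the ball quotients of \cite{Rohde}, then zero is a solution with $\kappa=0$.

The proof has three steps. As an algebraic function of the polarization, $F_g$ is a sum over Feynman graphs. This goes back to \cite{BCOV,Witten}, and we use the form developed in \cite{ABK,EMO,GKMW,CI}. The trivalent graphs in the sum produce the divergent Airy series, as observed in \cite{Couso}. This alone gives no bound for the physical amplitude, because the polarizations coming from complex conjugation lie on a transcendental submanifold of positive codimension, where large polynomials can be very small. Our first step shows that the polarizations with growth slower than $g!$ lie on an \emph{algebraic} hypersurface. For this we borrow the argument of Bombieri's transcendence theorem \cite{Bombieri}. The second step is an elliptic estimate, which carries slow growth from the physical amplitude to an open set of conjugate Hodge filtrations. The third is that these filtrations are Zariski dense.

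Section 2 introduces the propagator attached to a polarization, and Section 3 the graph sums. The density statement is in Section 4, the hypersurface is constructed in Section 5, and the elliptic estimate is in Section 6. Section 7 contains the proofs of the theorems and two corollaries. The appendices contain the routine computations.

\section{BCOV propagator on the Lagrangian cone}

Let $n=\dim B$, and trivialize $H=H^3(Y,\C)$ over $B$ by the Gauss-Manin connection. Let $\ip{\,,\,}$ be a fixed non-zero multiple of the intersection form. Let $\cL$ be the complement of the zero section in $\LL$. The tautological map $\Omega:\cL\to H$ is a Lagrangian immersion, with tangent space
$$
 T_X=H^{3,0}\oplus H^{2,1},\qquad X\in\cL .
$$
We view $F_g$ as a function on $\cL$, homogeneous of degree $2-2g$.

\begin{dfn}
A \textbf{polarization} at $X$ is a Lagrangian subspace $P\subset H$ complementary to $T_X$. We identify $P$ with $T_X^*$ by $p\mapsto\ip{p,\cdot}$. Given a reference polarization $P_0$, every polarization can be written uniquely as
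$$
 P=\{p+\Delta p\mid p\in P_0\},\qquad \Delta=\Delta(X,P)\in\Sym^2T_X .
$$
We call $\Delta$ the \textbf{propagator} of $P$.
\end{dfn}

The polarizations at $X$ form a Zariski open set of the Lagrangian Grassmannian. It is an affine space over $\Sym^2T_X$, of dimension
$$
 M=(n+1)(n+2)/2 ,
$$
and a change of $P_0$ translates $\Delta$.

Linear coordinates $X^0,\dots,X^n$ on $H/P_0$ are local coordinates on $\cL$. After choosing a Lagrangian complement to $P_0$, the cone is locally the graph of $df_0$ for a holomorphic function $f_0$. The tensor
$$
 C_{IJK}=\pa_I\pa_J\pa_Kf_0=\ip{\pa_I\pa_J\Omega,\pa_K\Omega}
$$
does not depend on these choices.

Let $P$ be a polarization which is constant, or which depends anti-holomorphically on $X$. Differentiating in $H$ and projecting along $P$ defines a connection $\nabla^P$ on $T\cL$. For a $(1,0)$-form $\beta$ we have
\begin{align}\label{flat}
 \nabla^P_I\beta_J=\pa_I\beta_J+C_{IJK}\Delta^{KL}\beta_L,\qquad
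 \pa_K\Delta^{IJ}=\Delta^{IL}C_{KLN}\Delta^{NJ}.
\end{align}
The first formula holds because $\pa_I\pa_J\Omega$ lies in $P_0$, and $p\in P_0$ projects to $-\Delta p$. For the second, write a vector of $P$ as $(v,f_0''v+p)$ with $v=\Delta p$. If $\pa_K$ kills this vector, then $\pa_Kv=0$ and $\pa_Kp_L=-C_{KLN}v^N$. Now differentiate $v=\Delta p$.

The \textbf{conjugate polarization} $P=\overline{T_X}$ is anti-holomorphic. We write $\Delta^c$ for its propagator and $\nabla^c$ for its connection. Set
\begin{align}\label{alpha}
 \alpha=D_jF_1\,dx^j-\kappa\,\pa\log\|\Omega\|^2 .
\end{align}
The following reformulation is well known \cite{GKMW}. We check it in Appendix \ref{app-hae}.

\begin{lem}\label{big}
Equations \eqref{hae1} and \eqref{haeg} are equivalent to
\begin{align*}
 \dbar\alpha_I&=\frac12C_{IJK}\,\dbar\Delta^{c,JK},\\
 \dbar F_g&=\frac12\,\dbar\Delta^{c,IJ}\Big(\nabla^c_I\pa_JF_{g-1}+\sum_{r=1}^{g-1}\pa_IF_r\,\pa_JF_{g-r}\Big),
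\end{align*}
where $\pa_IF_1$ stands for $\alpha_I$.
\end{lem}

\section{Feynman graph sum}

A stable graph $\Gamma$ is a connected graph with labeled legs and a genus $g_v\geq0$ at each vertex, such that $2g_v-2+\mathrm{val}(v)>0$. Its genus is $b_1(\Gamma)+\sum_v g_v$.

Fix $P_0$, and let $f_1,f_2,\dots$ be holomorphic functions on a coordinate polydisc in $\cL$. We put the tensor $\pa^{\mathrm{val}(v)}f_{g_v}$ at each vertex and $\Delta$ on each edge, and call the contraction $W_\Gamma(X,\Delta)$.

\begin{dfn}
For $2g-2+m>0$, the \textbf{graph sum} is
$$
 \cF_{g;I_1\cdots I_m}(X,\Delta)=\sum_\Gamma\frac{W_\Gamma(X,\Delta)_{I_1\cdots I_m}}{\abs{\mathrm{Aut}\,\Gamma}},
$$
taken over the stable graphs of genus $g$ with $m$ legs.
\end{dfn}

\begin{lem}\label{rules}
If $P$ is constant or anti-holomorphic and $\Delta=\Delta(X,P)$, then
\begin{align}\label{leg}
 \nabla^P_K\cF_{g;I_1\cdots I_m}=\cF_{g;KI_1\cdots I_m}.
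\end{align}
We have $\cF_{1;I}=\pa_If_1+\frac12C_{IJK}\Delta^{JK}$. For $g\geq2$, a variation of $\Delta$ at fixed $X$ gives
\begin{align}\label{cut}
 \delta\cF_g=\frac12\,\delta\Delta^{IJ}\Big(\cF_{g-1;IJ}+\sum_{r=1}^{g-1}\cF_{r;I}\,\cF_{g-r;J}\Big).
\end{align}
\end{lem}
\begin{proof}
The derivative of a vertex attaches a new leg to it. By \eqref{flat}, the derivative of an edge inserts into it a trivalent vertex of genus zero carrying the new leg. The connection terms do the same on the old legs. Every stable graph with $m+1$ legs arises once in this way, which proves \eqref{leg}. The formula for $\cF_{1;I}$ lists its two graphs. Equation \eqref{cut} is obtained by cutting the edge that is varied.
\end{proof}

\begin{prop}\label{solution}
For every solution there are, locally, unique holomorphic $df_1,f_2,f_3,\dots$ such that
$$
 \alpha_I=\cF_{1;I}(X,\Delta^c),\qquad F_g=\cF_g(X,\Delta^c).
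$$
The functions $\cF_g(X,P):=\cF_g(X,\Delta(X,P))$ and $\cF_{1;I}(X,P)\,dX^I$ do not depend on $P_0$.
\end{prop}
\begin{proof}
The form $\alpha_I-\frac12C_{IJK}\Delta^{c,JK}$ is holomorphic by Lemma \ref{big}, and closed by \eqref{flat}. This defines $df_1$. Suppose that $f_1,\dots,f_{g-1}$ have been found, and form $\cF_g$ with $f_g=0$. By Lemmas \ref{big} and \ref{rules}, the function $F_g-\cF_g(X,\Delta^c)$ is holomorphic. It is the only possible $f_g$.

Along a path of constant polarizations, Lemma \ref{rules} expresses the variation of $\cF_{1;I}$ and $\cF_g$ through $C$, $\delta\Delta$, $\nabla^P$ and the terms of lower genus. The objects $C$, $\delta\Delta$ and $\nabla^P$ do not depend on $P_0$. By induction on $g$, these equations determine all the functions from their values at any single polarization $P_1$. The graph sums with reference $P_1$, built from those values, solve the same equations, so they give the same functions. By the uniqueness just proved, they are the graph sums that the solution defines for the reference $P_1$.
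\end{proof}

For constant $P$, the holomorphic function $\cF_g(\cdot,P)$ is the \textbf{holomorphic limit} at $P$. It is convenient to exponentiate. With $\hbar=\lambda^2$, put
$$
 Z(X,P)=\exp\Big(\sum_{g\geq2}\hbar^{g-1}\cF_g(X,P)\Big)=\sum_{k\geq0}\hbar^kZ_k(X,P).
$$
Lemma \ref{rules} then becomes a linear equation. Under a variation of the constant polarization $P$,
\begin{align}\label{heat}
 \delta Z_k=\frac12\,\delta\Delta^{IJ}\Big(\nabla^P_I\pa_J+2\cF_{1;I}\,\pa_J+\cF_{1;IJ}+\cF_{1;I}\cF_{1;J}\Big)Z_{k-1}.
\end{align}

\section{Monodromy}

Let $S$ be a smooth connected quasi-projective variety carrying a smooth projective family of deformations of $Y$, with surjective Kodaira-Spencer maps. An open subset of the Hilbert scheme will do, since deformations are unobstructed and $H^2(Y,\mathcal O)=0$. The dichotomy in the next proposition appears in \cite{Cecotti}. We include a direct proof.

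\begin{prop}\label{dense}
If the Weil-Petersson metric is not locally symmetric, then the monodromy group of $S$ is Zariski dense in $Sp(H)$. In this case, for every non-empty open $V\subset\cL$, the set $\{\overline{T_X}\mid X\in V\}$ is Zariski dense in the Lagrangian Grassmannian, and $C$ does not vanish identically on $V$.
\end{prop}
\begin{proof}
Let $\fm$ be the intersection of $\mathfrak{sp}(H)$ with the complex Lie algebra of the generic Mumford-Tate group. We use two standard facts \cite{Andre,GGK}. The lifted period map takes values in one orbit of the real Mumford-Tate group. The identity component of the Zariski closure of the monodromy is a normal subgroup of the derived Mumford-Tate group, and it is non-trivial when the period map is non-constant.

The subspace $\fm$ is flat and stable under conjugation. At each point it is graded, $\fm=\bigoplus\fm^a$, where $\fm^a$ maps $H^{p,q}$ to $H^{p+a,q-a}$, and the dimensions of the $\fm^a$ are constant. By the first fact, $\fm^{-1}$ contains the derivatives $\theta_1,\dots,\theta_n$ of the period map. The vectors $e_i=\theta_i\Omega$ form a basis of $H^{2,1}$.

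Suppose that $\fm^{-3}=0$. For $\beta\in\fm^{-2}$ we get
$$
 0=\ip{[\theta_i,\beta]\Omega,\Omega}=-2\ip{\beta\Omega,e_i}.
$$
So $\beta\Omega=0$, and $\beta=0$ because $\beta$ is symplectic. Hence $\fm^{-2}=0$. Now let $\beta\in\fm^{-1}$. After subtracting a combination of the $\theta_i$, we may assume $\beta\Omega=0$. Then $\beta e_i=[\beta,\theta_i]\Omega=0$, and again $\beta=0$. Thus the orbit is Hermitian symmetric, and the period map from $B$ to it is a local isomorphism. The Weil-Petersson form is the curvature of the homogeneous bundle $H^{3,0}$, so the metric is locally symmetric.

Under our hypothesis, therefore, $\fm^{\pm3}\neq0$. Identify $\mathfrak{sp}(H)$ with $\Sym^2H$ under the Poisson bracket. Then $\Omega^2$ and $\bar\Omega^2$ lie in $\fm$ at every point. Differentiating $\Omega^2$ gives $\Omega e_i\in\fm$. Since $\ip{\Omega,\bar\Omega}\neq0$ and
$$
 \{\Omega e_i,\bar\Omega^2\}=2\ip{\Omega,\bar\Omega}\bar\Omega e_i,\qquad
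 \{\bar\Omega e_i,\Omega e_j\}=\ip{\bar\Omega,\Omega}e_ie_j ,
$$
the algebra $\fm$ contains $\Sym^2T_X$, and also its conjugate. These two subspaces generate $\mathfrak{sp}(H)$. As $\mathfrak{sp}(H)$ is simple, the second fact shows that the monodromy is Zariski dense.

By analytic continuation, the Zariski closure of $\{T_X\mid X\in V\}$ is the closure of the image of the whole universal cover of $S$. It is invariant under monodromy, hence under $Sp(H)$, so it is the full Lagrangian Grassmannian. The same follows for the conjugate set. Finally, $C=0$ on $V$ would make $T_X$ locally constant.
\end{proof}

\section{Dependence on the polarization}

\begin{dfn}
A sequence of functions $u_k$ is \textbf{factorial} if on each compact set $\abs{u_k}\leq A^{k+1}k!$ for some $A$. It is \textbf{slow} if on each compact set, and for each $\epsilon>0$, we have $\abs{u_k}\leq A_\epsilon\,\epsilon^kk!$ for some $A_\epsilon$.
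\end{dfn}

The conclusion of Theorem \ref{main} follows once we know that $F_g$ is not slow. The next two lemmas are proved in Appendix \ref{app-est}. We put $\abs\Delta=\sum_{I,J}\abs{\Delta^{IJ}}$.

\begin{lem}\label{elementary}
\begin{enumerate}
\item[(a)] Let $\sum_{k\geq0}z_k\hbar^k=\exp\sum_{k\geq1}u_k\hbar^k$. If $u_k$ is slow, so is $z_k$. For $\sigma\geq0$, a bound of the form $A^{k+1}(k!)^\sigma$ holds for $u_k$ if and only if one holds for $z_k$.
\item[(b)] Let $u_k$ be a factorial sequence of holomorphic functions on a connected complex manifold. Suppose that it is slow on a non-empty open subset, or on a non-empty real analytic totally real submanifold of maximal dimension. Then it is slow everywhere.
\end{enumerate}
\end{lem}

\begin{lem}\label{wick}
Let $V$ be a closed polydisc centered at $X_0$, and take $P_0$ as reference.
\begin{enumerate}
\item[(a)] There is a constant $A$, depending only on $V,f_0,f_1$, with the following property. If $\abs{Z_k(\cdot,P_0)}\leq A'\epsilon^kk!$ on $V$ for all $k$, then on the polydisc of half the radius
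$$
 \abs{Z_k(X,\Delta)}\leq AA'(k+1)\,k!\,\max\bracket{\epsilon,\ A\abs\Delta(1+\abs\Delta)^2}^k .
$$
\item[(b)] For $w\in T_X$, the function $Z_k(X,s\,w\otimes w)$ is a polynomial in $s$. Its coefficient of $s^{3k}$ has modulus at least $k!\,\big(\abs{C(w,w,w)}^2/288\big)^k$.
\end{enumerate}
\end{lem}

Part (a) says that near a slow polarization the growth rate vanishes to first order, while at infinity it increases at most cubically. These two properties force an algebraic constraint.

\begin{prop}\label{hypersurface}
Suppose $C\neq0$ at $X_0$. Let $\Sigma$ be the set of polarizations $P$ at $X_0$ for which $Z_k(\cdot,P)$ is slow on some neighborhood of $X_0$. Then $\Sigma$ lies in an algebraic hypersurface of $\Sym^2T_{X_0}\cong\C^M$, of degree less than $5M$.
\end{prop}
\begin{proof}
We may assume that $\Sigma$ is non-empty, and take $P_0\in\Sigma$. Consider the plurisubharmonic functions
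$$
 v_k(\Delta)=\frac1k\log\frac{\abs{Z_k(X_0,\Delta)}}{k!},\qquad\Delta\in\C^M .
$$
By Lemma \ref{wick}(a) they are locally bounded above, uniformly in $k$. So the upper semicontinuous regularization $v$ of $\limsup v_k$ is plurisubharmonic or identically $-\infty$. The constant $A$ in that lemma does not depend on $\epsilon$. Letting $k\to\infty$ and then $\epsilon\to0$, we find
\begin{align}\label{global}
 v(\Delta)\leq\log\abs\Delta+2\log(1+\abs\Delta)+\log A .
\end{align}
By Proposition \ref{solution}, any other point $\Delta_1\in\Sigma$ may serve as the reference. Hence
\begin{align}\label{lelong}
 v(\Delta)\leq\log\abs{\Delta-\Delta_1}+O(1)\qquad\text{as }\Delta\to\Delta_1,\quad\text{for each }\Delta_1\in\Sigma .
\end{align}

We claim that $v\not\equiv-\infty$. Otherwise Hartogs' lemma gives $v_k\to-\infty$ uniformly on compact sets. Choose $w$ with $C(w,w,w)\neq0$. By Lemma \ref{wick}(b) and the Cauchy inequality,
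$$
 \max_{\abs s=1}v_k(s\,w\otimes w)\geq\log\frac{\abs{C(w,w,w)}^2}{288}\qquad\text{for all }k\geq1,
$$
which is a contradiction.

We now use the theorem of H\"ormander and Bombieri \cite{Bombieri}, \cite[\S4.4]{Hormander}. It states that for every plurisubharmonic $\phi\not\equiv-\infty$ on $\C^M$ there is an entire function $h\not\equiv0$ with
$$
 \int_{\C^M}\abs h^2e^{-\phi}\,(1+\abs\Delta^2)^{-3M}<\infty .
$$
Take $\phi=2Mv$. By \eqref{lelong}, near each $\Delta_1\in\Sigma$ the weight $e^{-\phi}$ dominates a multiple of $\abs{\Delta-\Delta_1}^{-2M}$, which is not integrable. So $h$ vanishes on $\Sigma$. By \eqref{global},
$$
 \int_{\C^M}\abs h^2(1+\abs\Delta)^{-12M}<\infty ,
$$
so $h$ is a polynomial of degree less than $5M$.
\end{proof}

\section{Anti-holomorphic dependence}

The physical amplitude is evaluated at a polarization which moves with $X$. To apply Proposition \ref{hypersurface} we have to freeze it. Center the coordinates at a point $X_0$, use the maximum norm, and set
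$$
 b_k(X,W)=Z_k\big(X,\overline{T_{\bar W}}\big).
$$
There is $r>0$ such that all the $b_k$ are holomorphic for $\abs X,\abs W<3r$. The physical amplitude is the restriction to the totally real submanifold $W=\bar X$. For an arbitrary sequence of holomorphic functions, a bound on this submanifold would imply nothing off it. Here the anomaly equation supplies the estimate.

\begin{lem}\label{elliptic}
Let $\sigma\geq1$. If $\abs{b_k(X,\bar X)}\leq A^{k+1}(k!)^\sigma$ for $\abs X\leq2r$, then for some $A'$
$$
 \abs{b_k(X,W)}\leq (A')^{k+1}(k!)^\sigma\qquad\text{for }\abs X,\abs W\leq r .
$$
\end{lem}
\begin{proof}
By \eqref{heat}, we have $b_0=1$ and
$$
 \frac{\pa b_k}{\pa W^J}=L_Jb_{k-1}.
$$
Here $L_J$ is a differential operator of order at most two in $X$ alone. Its coefficients are holomorphic in $(X,W)$ and do not depend on $k$.

Fix $K\geq1$. For $0\leq k\leq K$ put
$$
 m_k=\sup\Big\{\abs{b_k(X,W)}\,e^{-K\abs{W-\bar X}}\ :\ \abs X\leq2r-\frac{kr}{K},\ \ \abs W\leq2r\Big\}.
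$$
Let $k\geq1$, let $(X,W)$ lie in the domain of $m_k$, and write $s=\abs{W-\bar X}$ and $W_t=\bar X+t(W-\bar X)$. Then
$$
 b_k(X,W)=b_k(X,\bar X)+\sum_J(W-\bar X)^J\int_0^1(L_Jb_{k-1})(X,W_t)\,dt .
$$
Apply the Cauchy inequality in $X$ on a polydisc of radius $r/K$. This polydisc stays in the domain of $m_{k-1}$, and the weight changes on it by a factor at most $e^r$. Therefore
$$
 \abs{(L_Jb_{k-1})(X,W_t)}\leq A_1K^2\,m_{k-1}\,e^{Kts}.
$$
The integral recovers one power of $K$, since $s\int_0^1e^{Kts}dt\leq e^{Ks}/K$. We obtain
$$
 m_k\leq A^{k+1}(k!)^\sigma+A_2K\,m_{k-1},
$$
with $A_1,A_2$ independent of $k$ and $K$. As $k!\leq K^k$ and $\sigma\geq1$, this gives $m_K\leq A_3^{K+1}K^{\sigma K}$. The lemma follows from $K^K\leq e^KK!$ and $s\leq2r$ for $\abs X,\abs W\leq r$.
\end{proof}

\begin{prop}\label{notslow}
If the Weil-Petersson metric is not locally symmetric, then $Z_k(X,\overline{T_X})$ is not slow on any non-empty open subset of $\cL$.
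\end{prop}
\begin{proof}
Suppose that it is slow on an open set. By Proposition \ref{dense}, this set contains a point $X_0$ with $C\neq0$. By Lemma \ref{elliptic} with $\sigma=1$, the sequence $b_k$ is factorial for $\abs X,\abs W<r$. It is slow on $W=\bar X$, so by Lemma \ref{elementary}(b) it is slow on the whole polydisc. Hence $\overline{T_{X'}}\in\Sigma$ for every $X'$ near $X_0$. These polarizations are Zariski dense by Proposition \ref{dense}. This contradicts Proposition \ref{hypersurface}.
\end{proof}

\section{Divergence}

\begin{proof}[Proof of Theorem \ref{main}]
If the upper limit were zero, $F_g$ would be slow on the preimage of $U$ in $\cL$. By Lemma \ref{elementary}(a), so would $Z_k(X,\overline{T_X})$. This contradicts Proposition \ref{notslow}.

The same holds on every open subset of $U$. Hence the closed sets
\begin{align}\label{Em}
 E_m=\big\{x\in U\ :\ \|F_g(x)\|\leq m^g(g!)^{1-1/m}\ \text{ for all }g\big\},\qquad m\geq1,
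\end{align}
have empty interior. The complement of their union is a dense $G_\delta$ set, and on it
\begin{align}\label{pointwise}
 \limsup_{g\to\infty}\frac{\log\|F_g(x)\|}{g\log g}\geq1 .
\end{align}
In particular \eqref{series} diverges there for all $\lambda\neq0$.
\end{proof}

\begin{eg}\label{optimal}
Choose coordinates with $X^0\neq0$. Take $f_1=-\kappa\log X^0$, and $f_g=0$ for $g\geq2$. Then $\cF_g(X,\Delta^c)$ is homogeneous of degree $2-2g$. The form $\cF_{1;I}(X,\Delta^c)\,dX^I$ is $\pa$-closed, invariant under scaling, and takes the value $-\kappa$ on the Euler field. So it has the shape \eqref{alpha}. By Lemmas \ref{big} and \ref{rules} we get a solution on a small open set. It is factorial by Lemmas \ref{wick}(a) and \ref{elementary}(a). Thus $g!$ cannot be improved in Theorem \ref{main}.
\end{eg}

For Theorem \ref{limits}, let $S$ be as in Section 4, now with bijective Kodaira-Spencer maps, and let $\cL$ denote the cone over $S$. The pairs $(X,P)$ form a smooth irreducible algebraic variety $\cP$, since the Hodge bundles are algebraic. By Proposition \ref{solution}, a solution on $S$ defines holomorphic functions $\cF_g$ on $\cP$.

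\begin{dfn}\label{finite}
A solution on $S$ is of \textbf{polynomial type} if there are a non-empty affine open set $\cP^\circ\subset\cP$, a closed embedding $\cP^\circ\subset\C^N$ and a constant $c$, such that each $\cF_g$ is the restriction of a polynomial of degree at most $cg$.
\end{dfn}

\begin{proof}[Proof of Theorem \ref{limits}]
Suppose that $\cF_g(\cdot,P)$ is slow on some open set. Then so is $Z_k(\cdot,P)$. By Lemma \ref{wick}(a), $Z_k$ is factorial on a non-empty open subset of $\cP$.

The degree of $Z_k$ is at most $2ck$. We use the Bernstein-Walsh inequality on an irreducible affine variety \cite{Sadullaev}: for a non-empty open set $V$ and a compact set $Q$ there is $A$ such that $\sup_Q\abs p\leq A^{\deg p}\sup_V\abs p$ for all polynomials $p$. It shows that $Z_k$ is factorial on $\cP^\circ$. The complement of $\cP^\circ$ is a proper analytic subset, so $Z_k$ is factorial on $\cP$ by the maximum principle.

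On the universal cover of $\cL$, the locus where $P$ is a polarization is the complement of a proper analytic subset, hence connected. By Lemma \ref{elementary}(b), $Z_k(\cdot,P)$ is slow on all of it. Choose $X_0$ with $C\neq0$. The solution is single-valued on $S$. So every monodromy translate of $P$ which is transverse to $T_{X_0}$ belongs to $\Sigma$. These translates are Zariski dense by Proposition \ref{dense}, which contradicts Proposition \ref{hypersurface}.
\end{proof}

Under an upper bound of any Gevrey order, such as the predicted $(2g)!$, the divergence also holds almost everywhere.

\begin{cor}
In the setting of Theorem \ref{main}, suppose that $\sup_U\|F_g\|\leq A^g(g!)^\sigma$ for some $A$ and $\sigma\geq1$. Then \eqref{pointwise} holds for almost every $x\in U$.
\end{cor}
\begin{proof}
Suppose that one of the sets \eqref{Em} has positive measure. Center the coordinates at a density point of its preimage $E\subset\cL$. By Lemmas \ref{elementary}(a) and \ref{elliptic}, the plurisubharmonic functions $\log\abs{b_k}/\log k!$, $k\geq2$, are uniformly bounded above. Their upper limit $u$ satisfies $u(X,\bar X)\leq1-1/m$ for $X\in E$.

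The function $u$ agrees with its upper semicontinuous regularization $u^*$ outside a pluripolar set \cite{BT}, and such a set has measure zero in $\{W=\bar X\}$. So $u^*\leq1-1/m$ at some point $(X,\bar X)$, and $u^*<1-1/(2m)$ near that point. By Hartogs' lemma $b_k$ is slow there, which contradicts Proposition \ref{notslow}.
\end{proof}

The theorem also bounds from below the ambiguity in any non-perturbative definition of \eqref{series}.

\begin{cor}
In the setting of Theorem \ref{main}, trivialize $\LL$ on $U$. Cover a punctured disc in the $\lambda$-plane by finitely many open sectors. On each sector let $\Phi_a(x,\lambda)$ be bounded, holomorphic in $\lambda$, and asymptotic to \eqref{series} for each $x\in U$. Then there is $A>0$ such that, on some overlap,
$$
 e^{A/\abs\lambda^2}\sup_{x\in U}\abs{\Phi_a-\Phi_b}
$$
is unbounded as $\lambda\to0$.
\end{cor}
\begin{proof}
Cut the disc into wedges along rays in the overlaps, and apply Cauchy's theorem on each wedge. This writes $2\pi iF_g$ as a sum of integrals of $\Phi_a\,\lambda^{1-2g}d\lambda$ over arcs of a fixed radius $\rho$, and of $(\Phi_a-\Phi_b)\lambda^{1-2g}d\lambda$ along the rays. If the conclusion fails, then for every $A$
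$$
 \sup_U\abs{F_g}\leq c\,\rho^{-2g}+c_A\,A^{1-g}(g-2)! .
$$
So $F_g$ is slow, contrary to Theorem \ref{main}.
\end{proof}

\appendix

\section{The anomaly equation on the cone}\label{app-hae}

\begin{proof}[Proof of Lemma \ref{big}]
Let $e_j=D_j\Omega\in H^{2,1}$. Let $e^0\in H^{0,3}$ and $e^k\in H^{1,2}$ be the basis of $\overline{T_X}\cong T_X^*$ dual to $\Omega,e_k$. The tensors in \eqref{hae1} and \eqref{haeg} are the components of the Gauss-Manin connection:
\begin{align}\label{GM}
 D_ie_j=C_{ijk}e^k,\qquad\pa_{\bar i}e_j=G_{j\bar i}\,\Omega,\qquad\pa_{\bar i}e^k=\bar C^{kl}_{\bar i}e_l,\qquad\pa_{\bar i}e^0\in\overline{T_X}.
\end{align}
The cubic tensor on $\cL$ satisfies $C(e_i,e_j,e_k)=C_{ijk}$ and $C(\Omega,\cdot,\cdot)=0$.

Let $p\in P_0$ be constant. Then
$$
 p+\Delta^cp=p(\Omega)\,e^0+p(e_k)\,e^k .
$$
Apply $\pa_{\bar i}$ and reduce modulo $\overline{T_X}$. By \eqref{GM} we get
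$$
 \pa_{\bar i}\Delta^c=\bar C^{kl}_{\bar i}\,e_k\otimes e_l .
$$

As vector fields on $\cL$, $\Omega$ is the Euler field and $e_j$ is the horizontal lift of $\pa_j$. So $e_j$ acts on homogeneous functions as $D_j$. By the first equation of \eqref{GM}, $D_je_k$ projects to zero along $\overline{T_X}$. Hence
$$
 \pa F_g(e_j)=D_jF_g,\qquad(\nabla^c\pa F_g)(e_j,e_k)=D_jD_kF_g ,
$$
and the same formulas hold for $\alpha$ in place of $\pa F_1$. All the objects are holomorphic along the fibres of $\cL$. This identifies the equations for $g\geq2$.

In genus one, $\alpha(\Omega)=-\kappa$, so $(\pa_{\bar i}\alpha)(\Omega)=0$. By the second equation of \eqref{GM},
$$
 (\pa_{\bar i}\alpha)(e_j)=\pa_{\bar i}D_jF_1+\kappa\,G_{j\bar i}.
$$
The right side of the genus one equation of the lemma vanishes on $\Omega$ and takes the value $\frac12C_{jkl}\bar C^{kl}_{\bar i}$ on $e_j$. This gives \eqref{hae1}.
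\end{proof}

\section{Estimates for graph sums}\label{app-est}

\begin{proof}[Proof of Lemma \ref{elementary}]
(a) On a fixed compact set, put
$$
 \|u\|_t=\sum_k\frac{t^k}{(k!)^\sigma}\sup\abs{u_k}.
$$
This norm is submultiplicative, because $i!\,j!\leq(i+j)!$. A bound $A^{k+1}(k!)^\sigma$ means that $\|u\|_t<\infty$ for some $t>0$. A sequence is slow if, with $\sigma=1$, this holds for all $t$. Both properties pass to $\exp u$, since $\|\exp u\|_t\leq\exp\|u\|_t$. Conversely, if $\|z\|_t$ is finite for some $t$, then $\|z-1\|_t<1$ for small $t$, and the series for $\log z$ converges.

(b) A submanifold as in the statement is locally $\mathbb R^N\subset\C^N$, and every open set contains one. Apply the two-constants theorem in one variable at a time. It gives $\theta>0$ such that a holomorphic function bounded by $1$ on a polydisc, and by $\delta\leq1$ on its real points, is bounded by $\delta^\theta$ on the polydisc of half the radius. Applied to $u_k/(A^{k+1}k!)$, this shows that $u_k$ is slow on an open set. Any other point is reached by a finite chain of such polydiscs.
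\end{proof}

\begin{proof}[Proof of Lemma \ref{wick}]
Let $\rho(y)$ be the sum of the terms of order at least three in the Taylor series of $f_0(X+y)$. Wick's theorem sums the stable graphs without legs:
$$
 e^{f_1(X)}Z(X,\Delta)=\exp\Big(\frac\hbar2\Delta^{IJ}\pa_{y^I}\pa_{y^J}\Big)\Big[e^{\rho(y)/\hbar}\,e^{f_1(X+y)}Z(X+y,P_0)\Big]\Big|_{y=0}.
$$
Collecting the powers of $\hbar$, we find
\begin{align}\label{conv}
 Z_k(X,\Delta)=e^{-f_1(X)}\sum_{j=0}^kR_j\big(e^{f_1}Z_{k-j}(\cdot,P_0)\big),
\end{align}
where
$$
 R_j\varphi=\sum_{m=0}^{2j}\frac1{(j+m)!\,m!}\Big(\frac12\Delta^{IJ}\pa_{y^I}\pa_{y^J}\Big)^{j+m}\Big[\rho(y)^m\varphi(X+y)\Big]\Big|_{y=0}.
$$
The sum stops at $m=2j$ because $\rho^m$ vanishes to order $3m$.

(a) Let $2r$ be the radius of $V$, and let $\mu$ bound $\abs\rho$ for $\abs{X-X_0}\leq r$ and $\abs y\leq r$. Put $l=j+m$, so that $j\leq l\leq3j$. By the Cauchy inequality, the $m$-th term of $R_j\varphi$ is at most
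$$
 \frac{(2l)!}{l!\,m!}\Big(\frac{\abs\Delta}{2r^2}\Big)^l\mu^m\sup_V\abs\varphi .
$$
Since $(2l)!/(l!\,m!)\leq4^l\,l!/m!\leq8^lj!$, it follows that
$$
 \abs{R_j\varphi}\leq j!\,\big(A\abs\Delta(1+\abs\Delta)^2\big)^j\sup_V\abs\varphi .
$$
Insert this in \eqref{conv} and use $j!\,(k-j)!\leq k!$.

(b) The only term of \eqref{conv} of degree $3k$ in $\Delta$ has $j=k$ and $m=2k$. It involves only the cubic part of $\rho$. For $\Delta=s\,w\otimes w$ it equals
$$
 s^{3k}\,\frac{(6k)!}{2^{3k}\,(3k)!\,(2k)!}\Big(\frac{C(w,w,w)}6\Big)^{2k}.
$$
The claim follows from $(6k)!\geq(3k)!\,(2k)!\,k!$.
\end{proof}

\end{document}
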